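\documentclass[oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\cro}{cr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Open necklaces, bounded crossings, and a basis for matrix invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The invariants of $d$ matrices of size $k$ under simultaneous conjugation are spanned, in characteristic zero, by products of traces of words. We solve the problem of choosing a basis among these products, for all $k$ and $d$. Cutting the words open produces an arc diagram, and one keeps the products whose diagram has no $(k+1)$-crossing. With coefficients of characteristic polynomials in place of traces, the same rule gives a basis over the integers, in every characteristic, and for every quiver. The proof combines a bijection with tableaux of bounded height and a triangularity argument.
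\end{abstract}

\maketitle

\section{Introduction}
Let $X_1,\dots,X_d$ be generic $k\times k$ matrices. The polynomials in their entries that are invariant under simultaneous conjugation form one of the classical rings of invariant theory. In characteristic zero it is generated by the traces of words in the $X_a$, and its relations come from the Cayley--Hamilton theorem~\cite{Pr76,Ra74}. In positive characteristic one needs all the coefficients of the characteristic polynomials of words~\cite{Do92}. These theorems do not say which products of generators should be kept to obtain a basis. For invariants of vectors and covectors, that question is answered by standard monomial theory. Here we answer it for matrices.

Our approach comes from arc diagrams. Burrill, Courtiel, Fusy, Melczer and Mishna~\cite{BCFMM}, building on Chen \emph{et al.}~\cite{CDDSY}, exploit the fact that the Ferrers diagram attached to a cut records the crossings among the arcs above that cut. Arcs can therefore be left \emph{open}, with a shape standing in for their missing endpoints, and a bound on crossings becomes a bound on height. The open arcs of~\cite{BCFMM} carry a row shape. We let them carry arbitrary shapes, and apply the idea to cyclic words, where the arcs that leave a cut eventually return to it.

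\subsection{Part 1. Necklaces and tableaux of bounded height}
A \emph{necklace} is a nonempty word on $\{1,\dots,d\}$, up to rotation. It is \emph{primitive} if it is not a proper power. Cutting a primitive necklace between two letters gives a \emph{strand}. Its \emph{future} and its \emph{past} are the infinite periodic words read forwards and backwards from the cut. Two strands \emph{cross} if one has the lexicographically smaller past and the other has the smaller future.

A \emph{cable} is a pair $(\gamma,j)$ made of a primitive necklace and a \emph{thickness} $j\geq1$. A \emph{system} is a finite multiset of cables. Its \emph{content} $(n_1,\dots,n_d)$ counts the letters, where the cable $(\gamma,j)$ counts as $j$ copies of $\gamma$. In a system, the thickness of a strand of $\gamma$ is the largest $j$ such that $(\gamma,j)$ occurs. The \emph{crossing level} of the system is the largest total thickness of a set of pairwise crossing strands.

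\begin{theorem}\label{thm:count}
The number of systems with content $(n_1,\dots,n_d)$ and crossing level at most $k$ is
\[
\sum_{\lambda}\ \sum_{\mu_1\vdash n_1,\dots,\mu_d\vdash n_d}\bigl(c^{\lambda}_{\mu_1,\dots,\mu_d}\bigr)^2,
\]
where $\lambda$ ranges over the partitions of height at most $k$, and $c^{\lambda}_{\mu_1,\dots,\mu_d}$ is the coefficient of the Schur function $s_\lambda$ in $s_{\mu_1}\cdots s_{\mu_d}$.
\end{theorem}

The proof is by an explicit map, which sends the crossing level to the height of $\lambda$.

\subsection{Part 2. A basis for matrix invariants}
For a word $\gamma=a_1\cdots a_m$, put $X_\gamma=X_{a_1}\cdots X_{a_m}$. Let $\sigma_j(\gamma)$ be the sum of the principal $j\times j$ minors of $X_\gamma$; it is unchanged by rotating $\gamma$. To a system $c$ we attach the invariant
\[
f_c=\prod_{(\gamma,j)\in c}\sigma_j(\gamma).
\]

\begin{theorem}\label{thm:main}
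For all $k$ and $d$, the products $f_c$, where $c$ has crossing level at most $k$, form a basis of the ring of invariants of $d$ matrices of size $k$. This holds over $\ZZ$, over $\QQ$, and over every algebraically closed field. In characteristic zero, the products of traces $\prod_{(\gamma,j)\in c}\tr(X_\gamma^{\,j})$, indexed by the same systems, also form a basis.
\end{theorem}

The closest earlier result concerns \emph{multilinear} invariants. These have a basis indexed by the permutations with no decreasing subsequence of length $k+1$; see Baik and Rains~\cite{BR}, and Raghavan, Samuel and Subrahmanyam~\cite{RSS}. When letters are allowed to repeat, specializing that basis only gives a spanning set. The whole ring has been described explicitly in small cases, notably for $k=2$ by Procesi~\cite{Pr84}, for two matrices of size $3$ by Teranishi~\cite{Te}, and for two matrices of size $4$ by Eshmatov, Garc\'ia-Mart\'inez and Turdibaev~\cite{EGT}. For general $k$ and $d$ there are bases in characteristic zero whose elements are sums over a symmetric group, with coefficients from representation theory~\cite{BCK,BHR}. To our knowledge, no explicit basis of products of generators was known for general $k$ and $d$, even over $\QQ$.

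Both theorems are proved for arbitrary quivers, which costs nothing extra. As consequences we get a basis for matrix covariants and a Gr\"obner basis for tensor trains.

Section~\ref{sec:classes} sets up the objects, and Section~\ref{sec:bij} contains the bijection. Linear independence, and the consequences, are treated in Section~\ref{sec:basis}.

\section{The combinatorial objects}\label{sec:classes}

\subsection{Quivers and their invariants}
Fix a finite directed graph whose arrows are numbered $1,\dots,d$. The arrow $a$ goes from $s(a)$ to $t(a)$. Give each vertex $v$ a dimension $k_v\geq1$, and let $X_a$ be a $k_{s(a)}\times k_{t(a)}$ matrix of variables. The group $\prod_v GL(k_v)$ acts by $X_a\mapsto g_{s(a)}X_ag_{t(a)}^{-1}$. We write $R_K$ for the ring of invariants over an infinite field $K$, and $R_\ZZ$ for the set of elements of $R_\QQ$ with integer coefficients.

From now on a necklace is a closed path up to rotation. Cables, systems, contents and $f_c$ are defined as before. The setting of the introduction is the graph with one vertex and $d$ loops. We use two known results.
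\begin{itemize}
\item The ring $R_\QQ$ is generated by the traces of necklaces (Le Bruyn and Procesi~\cite{LP}).
\item For $K$ algebraically closed, $R_K$ is generated by the $\sigma_j(\gamma)$, where $\gamma$ ranges over all necklaces (Donkin~\cite{Do92,Do94}).
\end{itemize}

\subsection{Strands}
A \emph{strand} is a periodic two-sided infinite path with a marked cut,
\[
\ell=\cdots a_{-2}a_{-1}\,|\,a_0a_1\cdots.
\]
It lies \emph{at} the vertex $s(a_0)$, and its \emph{letter} is $a(\ell)=a_0$. Moving the cut one place to the right gives the strand $\ell^+$. A primitive necklace of length $m$ has $m$ distinct strands. Put $\beta=1/(d+2)$, and encode the past and the future by
\[
x(\ell)=\sum_{i\geq1}a_{-i}\beta^i,\qquad y(\ell)=\sum_{i\geq1}a_{i-1}\beta^i.
\]
These numbers lie strictly between $0$ and $1$, and their order is the lexicographic order on words. By periodicity, \emph{either one of them determines $\ell$}. If $a=a(\ell)$, then
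\begin{equation}\label{eq:shift}
x(\ell^+)=\beta\bigl(a+x(\ell)\bigr),\qquad y(\ell)=\beta\bigl(a+y(\ell^+)\bigr).
\end{equation}

Let $\ell$ and $\ell'$ be strands at the same vertex with $x(\ell)<x(\ell')$. If $y(\ell)>y(\ell')$ they \emph{cross}, and we write $\ell\to\ell'$. If $y(\ell)<y(\ell')$ they \emph{nest}, and we write $\ell<\ell'$. Both relations are transitive. By~\eqref{eq:shift}, two strands with the same letter are in the same relation as their shifts.

For a system $c$, let $h_c(\ell)$ be the thickness of $\ell$, taken to be $0$ if $\ell$ is not a strand of $c$. Let $\cro_v(c)$ be the largest total thickness of a set of pairwise crossing strands at $v$. The system is \emph{admissible} if $\cro_v(c)\leq k_v$ for all $v$.

\subsection{Arc diagrams}
Number the cables of $c$ by weakly increasing thickness. If the $r$th cable is $(\gamma,j)$, create an \emph{arc} $(\ell,r,i)$ for each strand $\ell$ of $\gamma$ and each $1\leq i\leq j$. The arcs at a vertex $v$ carry two total orders. The \emph{left order} compares the triples $(x(\ell),r,i)$ lexicographically, and the \emph{right order} compares the triples $(y(\ell),r,-i)$. Let $\pi_v$ be the permutation that sends the left rank of each arc to its right rank. The sorting of rotations of necklaces goes back to Gessel and Reutenauer~\cite{GR}; here we sort in both directions.

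To draw $\pi_v$, place the left endpoints in decreasing order, followed by the right endpoints in increasing order, as in Figure~\ref{fig:ex}. Mutually crossing arcs are then decreasing subsequences. Two arcs on the same strand cross exactly when they come from the same cable. Hence the longest decreasing subsequence of $\pi_v$ has length $\cro_v(c)$.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.95]
\foreach \x/\w in {1/2211,2/2112,3/1221,4/1122,5/1122,6/1221,7/2112,8/2211}
 {\node[fill,circle,inner sep=1pt,label=below:{\scriptsize $\w$}] (n\x) at (\x,0){};}
\draw[bend left=45] (n1) to (n5);
\draw[bend left=45] (n2) to (n7);
\draw[bend left=45] (n3) to (n6);
\draw[bend left=45] (n4) to (n8);
\draw[dotted] (4.5,-0.5)--(4.5,1.4);
\end{tikzpicture}
\caption{The diagram of the cable $(1122,1)$. \textit{Left.} The pasts. \textit{Right.} The futures. The permutation is $4231$ and the crossing level is $3$.}
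\label{fig:ex}
\end{figure}

The positions of $\pi_v$ split into consecutive intervals $I(a)$, one for each arrow entering $v$, according to the first letter of the past. The values split into intervals $J(a)$, one for each arrow leaving $v$, according to the first letter of the future. Both $I(a)$ and $J(a)$ have size $n_a$. Let $W_a$ be the factor of $\pi_{t(a)}$ in positions $I(a)$, and let $U_a$ be the subword of $\pi_{s(a)}$ with values in $J(a)$. The shift $(\ell,r,i)\mapsto(\ell^+,r,i)$ preserves both orders on the arcs with letter $a$. Writing $\st$ for standardization, we get
\begin{equation}\label{eq:glue}
\st(W_a)=\st(U_a).
\end{equation}

\subsection{Tableau classes}
We write $P(w)$ and $Q(w)$ for the Robinson--Schensted tableaux of a permutation $w$. The \emph{move} on the values $\{i-1,i,i+1\}$ does nothing if $i$ is located between the other two. Otherwise it exchanges the leftmost and the rightmost of the three, which are then consecutive values. Moves act on standard tableaux through their reading words; they are the elementary dual equivalences.

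For a standard tableau $T$ and an interval $J$, let $T|_J$ be the standardized rectification of the part of $T$ with entries in $J$. Given a partition $\cJ$ of the entries into intervals, a \emph{$\cJ$-class} is an equivalence class of standard tableaux under the moves whose three values lie in a single interval. The following facts are classical; see Haiman~\cite{Ha} and Fulton~\cite{Fu}.
\begin{enumerate}
\item[(A)] A move on $w$ fixes $Q(w)$ and acts as the same move on $P(w)$. A move on $w^{-1}$ is a Knuth relation on three adjacent positions of $w$, or is trivial. It fixes $P(w)$ and acts as the same move on $Q(w)$.
\item[(B)] The tableau $P(w)|_J$ is the insertion tableau of the standardized subword with values in $J$, and $Q(w)|_I$ is the recording tableau of the factor in positions $I$. Moves inside $J$ commute with $T\mapsto T|_J$.
\item[(C)] The map $T\mapsto(T|_J)_{J\in\cJ}$ is a bijection from any $\cJ$-class to the set of all tuples of standard tableaux of certain shapes $(\mu_J)$. The number of $\cJ$-classes of shape $\lambda$ with given $(\mu_J)$ is $c^\lambda_{(\mu_J)}$.
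\end{enumerate}
Passing from $P(\pi_v)$ to its $\cJ$-class is our way of opening arcs. We forget where each arc ends inside its interval, but we keep the shapes.

\section{The bijection}\label{sec:bij}
Fix a content $n=(n_a)$. We may assume that at each vertex the entering and leaving arrows have the same total content, since otherwise there are no systems and no nonzero invariants. The intervals $I(a)$ and $J(a)$ depend only on $n$.

A \emph{tableau datum} of content $n$ gives each vertex $v$ a shape $\lambda_v$ and two classes of standard tableaux of that shape: a class $\cP_v$ for the intervals $J(a)$, and a class $\cQ_v$ for the intervals $I(a)$. For each arrow $a$, we require that the shape of $\cP_{s(a)}$ on $J(a)$ equal the shape of $\cQ_{t(a)}$ on $I(a)$.

\begin{lemma}\label{lem:dim}
The component of multidegree $n$ of $R_\QQ$ has dimension equal to the number of tableau data of content $n$ in which every $\lambda_v$ has height at most $k_v$.
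\end{lemma}

\begin{proof}
By the Cauchy formula, the polynomials of degree $n_a$ in $X_a$ decompose as a sum over $\mu_a\vdash n_a$. Each term is the tensor product of the Schur module of shape $\mu_a$ at $t(a)$ and the dual of the one at $s(a)$. Taking invariants at every vertex gives the dimension
\[
\sum_{(\mu_a)}\ \prod_v\ \sum_{\lambda\text{ of height}\,\leq k_v}
c^{\lambda}_{(\mu_a:\,s(a)=v)}\;c^{\lambda}_{(\mu_a:\,t(a)=v)}.
\]
By (C), this is the stated number of data.
\end{proof}

For a system $c$, let $\phi(c)$ consist of the classes of $P(\pi_v)$ and $Q(\pi_v)$, for all $v$. It is a tableau datum by (B) and~\eqref{eq:glue}. By Schensted's theorem, $\lambda_v$ has height $\cro_v(c)$. This is the property~\cite[Proposition~3]{BCFMM} at the central cut of the diagram.

\begin{proposition}\label{prop:bij}
The map $\phi$ is a bijection from the systems of content $n$ to the tableau data of content $n$.
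\end{proposition}

\begin{proof}
\textbf{Injectivity.} The plan is to close the open arcs one letter at a time. Suppose that $\phi(c)=\phi(c')$, and use primes for objects attached to $c'$. For a path $u$ starting at $v$, let $J(u)$ be the interval of values of $\pi_v$ given by the arcs whose future begins with $u$. The paths of length $r$, in lexicographic order, define a partition $\cJ^r_v$ into intervals. We claim that for all $r\geq1$:
\begin{enumerate}
\item[(i)] $|J(u)|=|J'(u)|$ for every path $u$ of length $r$;
\item[(ii)] $P(\pi_v)$ and $P(\pi'_v)$ are in the same $\cJ^r_v$-class, for every $v$.
\end{enumerate}
For $r=1$ this is part of the hypothesis. Assume it for $r$.

Fix an arrow $a$ and let $w=t(a)$. By (A), we can transform $\pi_w$ into $\pi'_w$ in two phases. First, moves inside the intervals of $\cJ_w^r$ change $P(\pi_w)$ to $P(\pi'_w)$. Then, Knuth relations inside the intervals $I(b)$ change $Q(\pi_w)$ to $Q(\pi'_w)$. We follow the factor $W_a$ through this process.

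A nontrivial move of the first phase exchanges two consecutive values in some $J(u)$. It does not change how many values of $W_a$ lie in each interval. If both exchanged values are in $W_a$, so is the third value, which is located between them. In this case $\st(W_a)$ undergoes a move among the values coming from $J(u)$. Otherwise $\st(W_a)$ is unchanged. The second phase changes neither the set of values of $W_a$ nor $P(\st W_a)$.

Under the shift, the values of $W_a$ in $J(u)$ correspond to the interval $J(au)$. This proves (i) for $r+1$. By~\eqref{eq:glue} and (B), we also have $P(\st W_a)=P(\pi_{s(a)})|_{J(a)}$. So this tableau is taken to $P(\pi'_{s(a)})|_{J(a)}$ by moves inside the intervals corresponding to the $J(au)$.

Now fix $v$, and apply these moves to $P(\pi_v)$, for each arrow $a$ leaving $v$. The result lies in $\cP_v$ and has the same restriction as $P(\pi'_v)$ to every $J(a)$. By (C), it equals $P(\pi'_v)$. This proves (ii) for $r+1$, and the claim follows.

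Take $r$ so large that distinct strands occurring in $c$ or $c'$ have futures that differ within $r$ letters. By (i), the two systems have the same strands, and each nonempty $J(u)$ consists of the arcs on a single strand, of a necklace $\gamma$ say. The subword with values in $J(u)$ is an increasing succession of decreasing runs, one for each cable on $\gamma$. Thus the column lengths of its shape are the thicknesses of these cables. By (ii), this shape is the same for $c$ and $c'$. Therefore $c=c'$.

\textbf{Surjectivity.} Neither set depends on the $k_v$, so we may take them all larger than $\sum_a n_a$. By Lemma~\ref{lem:dim}, the number of data is then the dimension of a space spanned by the products of traces of content $n$. Every necklace is a power of a unique primitive one, so these products are indexed by systems. Hence there are at least as many systems as data, and the injection $\phi$ is onto.
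\end{proof}

Theorem~\ref{thm:count} is the case of a single vertex, by (C). In general we obtain the following.

\begin{corollary}\label{cor:dim}
The number of admissible systems of content $n$ is the dimension of $R_\QQ$ in multidegree $n$.
\end{corollary}

\section{Admissible systems as a basis}\label{sec:basis}
It remains to prove linear independence. We attach to each admissible system $c$ a monomial $m(c)$ in the matrix entries, and show that the coefficients of these monomials in the $f_{c'}$ form a unitriangular matrix.

\subsection{Colourings}
The Cauchy--Binet formula gives
\[
\sigma_j(\gamma)=\sum_{(S_\ell)}\ \prod_{\ell}\det\bigl(X_{a(\ell)}\bigr)_{S_\ell,S_{\ell^+}}.
\]
Here $\ell$ runs over the strands of $\gamma$, and $S_\ell$ is a $j$-subset of $\{1,\dots,k_v\}$ when $\ell$ lies at $v$. A \emph{colouring} of a system is a choice, for each of its cables, of such sets and of bijections $S_\ell\to S_{\ell^+}$. Each assignment $p\mapsto q$ in one of these bijections is a \emph{step} $(\ell,p,q)$, and contributes the variable $(X_{a(\ell)})_{pq}$. The product over all steps is the \emph{monomial} of the colouring. Thus $f_c$ is a signed sum of the monomials of the colourings of $c$.

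Fix an admissible system $c$ and write $h=h_c$. For a strand $\ell$ of $c$, let $\delta(\ell)$ be the maximum of $h(\ell_1)+\dots+h(\ell_r)$ over all chains $\ell_1\to\cdots\to\ell_r\to\ell$ of strands of $c$, with $r\geq0$. Put
\[
C(\ell)=\{\delta(\ell)+1,\dots,\delta(\ell)+h(\ell)\}.
\]
This is a weighted form of Viennot's shadow lines~\cite{Vi}. Admissibility gives $C(\ell)\subseteq\{1,\dots,k_v\}$. We need two more properties.
\begin{enumerate}
\item[(D)] If $u\to\ell$, then $\delta(\ell)\geq\delta(u)+h(u)$. So two strands at the same vertex that share a colour are equal or nested.
\item[(E)] If $1\leq p\leq\delta(\ell)+h(\ell)$, then $p\in C(u)$ for some strand $u$ with $u=\ell$ or $u\to\ell$. Indeed, the colour sets along an optimal chain cover this range.
\end{enumerate}
The \emph{canonical colouring} gives the cable $(\gamma,j)$ the steps $(\ell,\delta(\ell)+i,\delta(\ell^+)+i)$, for $\ell$ a strand of $\gamma$ and $1\leq i\leq j$. It has sign $+1$, and we let $m(c)$ be its monomial. Every canonical step $(\ell,p,q)$ satisfies $q-p=F(\ell)$, where
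\[
F(\ell)=\delta(\ell^+)-\delta(\ell).
\]

\noindent\textbf{Example.} In Figure~\ref{fig:ex}, the strands with futures $1122$, $1221$, $2211$, $2112$ have colours $3,2,1,2$. Hence $m(c)=(X_1)_{32}(X_1)_{21}(X_2)_{12}(X_2)_{23}$.
\medskip

The next lemma is a version of the path crossing inequality of last passage percolation.

\begin{lemma}\label{lem:mono}
If $\ell<\ell'$ are strands of $c$ with the same letter, then $F(\ell)\geq F(\ell')$.
\end{lemma}

\begin{proof}
Let $a$ be the common letter. We use induction on $\delta(\ell)+\delta({\ell'}^+)$. The inequality is clear unless $\delta(\ell)>\delta(\ell')$ or $\delta({\ell'}^+)>\delta(\ell^+)$.

In the first case, choose $u\to\ell$ with $\delta(\ell)=\delta(u)+h(u)$. By (D), we do not have $u\to\ell'$. Since $x(u)<x(\ell')$, this forces $y(\ell)<y(u)<y(\ell')$. So $u$ has letter $a$, and $u<\ell'$. From $u^+\to\ell^+$ and (D) we get $F(\ell)\geq F(u)$. By induction, $F(u)\geq F(\ell')$.

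In the second case, choose $u^+\to{\ell'}^+$ with $\delta({\ell'}^+)=\delta(u^+)+h(u)$. We do not have $u^+\to\ell^+$, while $y(u^+)>y(\ell^+)$. Hence $x(\ell^+)<x(u^+)<x({\ell'}^+)$. So $u$ has letter $a$, and $\ell<u\to\ell'$. Now (D) gives $F(u)\geq F(\ell')$, and by induction $F(\ell)\geq F(u)$.
\end{proof}

We can now recover a system from its monomial, much as one decomposes a flow into noncrossing routes~\cite{DKK}.

\begin{lemma}\label{lem:inj}
An admissible system $c$ is determined by $m(c)$.
\end{lemma}

\begin{proof}
Let $Y_{v,p}$ be the multiset of futures of $\ell$, taken over the canonical steps $(\ell,p,q)$ with $\ell$ at $v$. The futures of $\ell^+$, taken over the canonical steps that end at a vertex $w$ with colour $q$, then form $Y_{w,q}$.

Consider two such steps $(\ell,p,q)$ and $(\ell',p',q)$, with letters $a$ and $a'$. By (D), the strands $\ell^+$ and ${\ell'}^+$ are equal or nested. If $a<a'$, then $\ell^+<{\ell'}^+$ by~\eqref{eq:shift}. If $a=a'$ and $p<p'$, then $F(\ell)>F(\ell')$, and $\ell^+<{\ell'}^+$ by Lemma~\ref{lem:mono}. So the sorted list $Y_{w,q}$ is cut into consecutive segments indexed by the pairs $(a,p)$ in lexicographic order. The length of a segment is the exponent of $(X_a)_{pq}$ in $m(c)$, and prefixing $a$ to its words gives its contribution to $Y_{s(a),p}$.

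Truncation weakly preserves the lexicographic order. Hence $m(c)$ and the truncations of all the $Y_{v,p}$ to $r$ letters determine their truncations to $r+1$ letters. Starting from $r=0$, we recover these multisets. Finally, for a strand $\ell$ of $\gamma$ at $v$, the $i$th nonzero multiplicity of its future in $Y_{v,1},Y_{v,2},\dots$ is the number of cables $(\gamma,j)$ with $j\geq i$.
\end{proof}

\subsection{An energy inequality}
The \emph{energy} of a system $c'$ is
\[
E(c')=\beta\sum_{(\gamma,j)\in c'}j\sum_{\ell\text{ strand of }\gamma}a(\ell)\,y(\ell^+).
\]
We show that $c$ has the largest energy among the systems in which $m(c)$ can appear. The tool is a family of convex potentials, as in monotone optimal transport. For a vertex $v$, a colour $p$ and $y\in[0,1]$, define
\[
\xi_{v,p}(y)=\min\{x(u):\ u\text{ a strand of $c$ at }v,\ p\in C(u),\ y(u)\geq y\},
\qquad \psi_{v,p}(y)=\int_0^y\xi_{v,p},
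\]
where the minimum of the empty set is $1$. By (E), every strand $u$ of $c$ at $v$ satisfies
\begin{equation}\label{eq:xi}
\xi_{v,p}(y)\leq x(u)\quad\text{whenever}\quad y(u)\geq y\ \text{ and }\ \delta(u)+h(u)\geq p.
\end{equation}
For an arrow $a$ from $v$ to $w$, set
\[
\Delta_{a,p,q}(y)=\psi_{w,q}(y)-\psi_{v,p}\bigl(\beta(a+y)\bigr)-\beta ay.
\]

\begin{lemma}\label{lem:min}
If $(\ell,p,q)$ is a canonical step with letter $a$, then $\Delta_{a,p,q}$ attains its minimum on $[0,1]$ at $y(\ell^+)$.
\end{lemma}

\begin{proof}
The function is continuous and piecewise linear, with slope
\[
\xi_{w,q}(y)-\beta\bigl(a+\xi_{v,p}(\beta(a+y))\bigr).
\]

Let $y<y(\ell^+)$. Then $\ell$ takes part in the minimum defining $\xi_{v,p}(\beta(a+y))$. So this minimum is $x(u)$, where $p\in C(u)$ and, by (D), $u\leq\ell$. As $\beta(a+y)\leq y(u)\leq y(\ell)$, the strand $u$ has letter $a$, and $y(u^+)\geq y$. Lemma~\ref{lem:mono} gives
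\[
\delta(u^+)+h(u)\geq p+F(u)\geq p+F(\ell)=q.
\]
By~\eqref{eq:xi}, $\xi_{w,q}(y)\leq x(u^+)=\beta(a+x(u))$. The slope is at most $0$.

Let $y>y(\ell^+)$. If $\xi_{w,q}(y)\geq\beta(a+1)$, the slope is at least $0$. Otherwise $\xi_{w,q}(y)=x(u^+)$, where $q\in C(u^+)$ and $y(u^+)\geq y$. By (D), $\ell^+<u^+$, so that $x(\ell^+)<x(u^+)<\beta(a+1)$. Thus $u$ has letter $a$, and $\ell<u$. Lemma~\ref{lem:mono} gives
\[
\delta(u)+h(u)\geq q-F(u)\geq q-F(\ell)=p.
\]
Since $y(u)\geq\beta(a+y)$, we get $\xi_{v,p}(\beta(a+y))\leq x(u)$ from~\eqref{eq:xi}. The slope is again at least $0$.
\end{proof}

\begin{proposition}\label{prop:energy}
Suppose that a colouring of a system $c'$ has monomial $m(c)$. Then $E(c')\leq E(c)$. If equality holds, then for every step $(\ell,p,q)$ of this colouring, $\ell$ is a strand of $c$ and $p\in C(\ell)$.
\end{proposition}

\begin{proof}
For a step $(\ell,p,q)$ whose letter $a$ goes from $v$ to $w$, we have
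\[
\Delta_{a,p,q}(y(\ell^+))=\psi_{w,q}(y(\ell^+))-\psi_{v,p}(y(\ell))-\beta a\,y(\ell^+).
\]
The steps of a colouring form cycles, so the potentials cancel when we sum over all steps. The total is $-E(c')$. It is at least the sum of the minima of the same functions, and this sum depends only on the monomial. By Lemma~\ref{lem:min}, applied to the canonical colouring of $c$, the sum of the minima is $-E(c)$. This proves the inequality.

If equality holds, every step attains its minimum. For each coloured strand $(\ell,p)$ of the colouring, lying at $v$, and for $\varepsilon$ near $0$, put
\[
B_{\ell,p}(\varepsilon)=\psi_{v,p}(y(\ell)+\varepsilon)-\psi_{v,p}(y(\ell))-x(\ell)\varepsilon.
\]
Using~\eqref{eq:shift}, every step satisfies
\[
0\leq\Delta_{a,p,q}(y(\ell^+)+\varepsilon)-\Delta_{a,p,q}(y(\ell^+))=B_{\ell^+,q}(\varepsilon)-B_{\ell,p}(\beta\varepsilon).
\]
Going backwards around a cycle of steps, we find $B_{\ell,p}(\varepsilon)\geq B_{\ell,p}(\beta^r\varepsilon)$ for arbitrarily large $r$. Hence $B_{\ell,p}\geq0$ near $0$.

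Let $\mathcal U$ be the set of strands $u$ of $c$ at $v$ with $p\in C(u)$, and suppose that $\ell\notin\mathcal U$. Then $y(\ell)\neq y(u)$ for all $u\in\mathcal U$, so $\xi_{v,p}$ is constant near $y(\ell)$. Thus $B_{\ell,p}$ is linear near $0$, and its slope must vanish. This means that $\xi_{v,p}(y(\ell))=x(\ell)<1$. Therefore $x(\ell)=x(u)$ for some $u\in\mathcal U$, and $\ell=u$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Give the variable $(X_a)_{pq}$ the weight $(k_{s(a)}+1-p)(k_{t(a)}+1-q)$, and let $\omega$ be the total weight of a monomial. For an admissible system $c$, define
\[
\kappa(c)=\Bigl(E(c),\ \sum_\ell h_c(\ell),\ -\omega(m(c))\Bigr).
\]
These triples are compared lexicographically.

\begin{proposition}\label{prop:tri}
Let $c$ and $c'$ be admissible. The coefficient of $m(c)$ in $f_c$ is $1$. If $c'\neq c$ and $m(c)$ appears in $f_{c'}$, then $\kappa(c')<\kappa(c)$.
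\end{proposition}

\begin{proof}
Take a colouring of $c'$ with monomial $m(c)$, and assume that $\kappa(c')\geq\kappa(c)$. It suffices to show that $c'=c$ and that the colouring is canonical.

By Proposition~\ref{prop:energy}, the energies are equal, every strand of $c'$ is a strand of $c$, and every set $S_\ell$ lies in $C(\ell)$. Hence $h_{c'}\leq h_c$ everywhere. The second coordinate of $\kappa$ forces $h_{c'}=h_c$, so the two systems have the same function $\delta$.

The $i$th smallest element of each $S_\ell$ is at least $\delta(\ell)+i$. For given sets, the rearrangement inequality shows that the increasing bijections, and only they, maximize the weight. So the weight $\omega(m(c))$ of our colouring is at most $\omega(m(c'))$, with equality only if it is the canonical colouring of $c'$. The third coordinate of $\kappa$ forces equality. Then $m(c')=m(c)$, and $c'=c$ by Lemma~\ref{lem:inj}.
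\end{proof}

Theorem~\ref{thm:main} is the case of one vertex in the following statement.

\begin{theorem}\label{thm:quiver}
For every quiver and all dimensions $k_v$, the $f_c$ with $c$ admissible form a basis of $R_\ZZ$, of $R_\QQ$, and of $R_K$ for every algebraically closed field $K$. In characteristic zero, the products $\prod_{(\gamma,j)\in c}\tr(X_\gamma^{\,j})$ with $c$ admissible also form a basis.
\end{theorem}

\begin{proof}
Fix a content. By Proposition~\ref{prop:tri}, the coefficients of the $m(c)$ in the $f_{c'}$ form a unitriangular integer matrix. Hence the $f_c$ are linearly independent over every field. By Corollary~\ref{cor:dim}, they form a basis of $R_\QQ$. The inverse of the matrix has integer entries, so each element of $R_\ZZ$ has integer coordinates in this basis. All products of Donkin's generators lie in $R_\ZZ$, so the $f_c$ span $R_K$.

In characteristic zero, Newton's identities express $\sigma_j(\gamma)$ as a polynomial in the $\tr(X_\gamma^{\,i})$ with $i\leq j$. Replacing a cable by thinner cables on the same necklace preserves admissibility. So the admissible products of traces span. Their number in each multidegree is the dimension, and they form a basis.
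\end{proof}

\noindent\textbf{Example.} Take two matrices. The necklaces $1$ and $2$ cross nothing. There are eight systems of content $(3,3)$ that do not use them. We list them below, omitting thicknesses equal to $1$.
\[
\begin{array}{c|c@{\qquad}c|c}
\text{system}&\text{level}&\text{system}&\text{level}\\\hline
12,\ 12,\ 12&2&111222&4\\
112,\ 122&3&(12,2),\ 12&4\\
112122&3&1122,\ 12&5\\
112212&3&(12,3)&6
\end{array}
\]
Four are admissible for $k=3$. This agrees with Teranishi's Hilbert series~\cite{Te}. After removing the factors that involve a single matrix, that series is
\[
\frac{1+s^3t^3}{(1-st)(1-s^2t)(1-st^2)(1-s^2t^2)},
\]
and its coefficient of $s^3t^3$ is $4$.

\subsection{Consequence: open words}
A \emph{covariant} is a polynomial map from $d$-tuples of $k\times k$ matrices to $k\times k$ matrices that commutes with conjugation. Covariants form the noncommutative trace algebra.

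\begin{corollary}
Over $\QQ$ or an algebraically closed field, the covariants have a basis made of the products $f_cX_w$. Here $c$ is a system and $w$ is a possibly empty word on $\{1,\dots,d\}$, such that $c$ together with the cable $(w\,(d+1),1)$ has crossing level at most $k$.
\end{corollary}

\begin{proof}
The map $\Phi\mapsto\tr(\Phi X_{d+1})$ identifies covariants with the invariants of $d+1$ matrices that are linear in the last one. Apply Theorem~\ref{thm:main}.
\end{proof}

Next, take vertices $0,1,\dots,m$, identify $m$ with $0$, and set $k_0=1$. Let $A_i$ be a set of arrows from $i-1$ to $i$. For $u\in A_1\times\dots\times A_m$, the product $X_u$ is a scalar. The kernel $\mathfrak p$ of the substitution $z_u\mapsto X_u$ is the ideal of the variety of \emph{tensor trains}, or matrix product states. For $0<i<m$, arrange the variables $z_u$ in a matrix $Z_i$. Its rows are the prefixes of length $i$, ordered lexicographically from the right. Its columns are the suffixes, ordered lexicographically from the left.

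\begin{corollary}
Over any field, the minors of size $k_i+1$ of the matrices $Z_i$ form a Gr\"obner basis of $\mathfrak p$, for any term order that selects their antidiagonal terms. Such orders exist.
\end{corollary}

For $m=3$, compare the Gr\"obner bases of double determinantal ideals of Fieldsteel and Klein~\cite{FK}.

\begin{proof}
The minors lie in $\mathfrak p$, because $Z_i$ specializes to a matrix of rank at most $k_i$. Give $z_u$ the weight $-\sum_{r<s}u_ru_s\beta^{s-r+1}$. Up to terms that depend only on the row or only on the column, this is $-xy$, where $x$ and $y$ encode the prefix and the suffix. By the rearrangement inequality, any order refining degree and then this weight selects the antidiagonals.

It remains to show that the monomials divisible by no antidiagonal are independent modulo $\mathfrak p$. List the factors of such a monomial twice, lexicographically from the right and from the left, breaking ties in the same way. Let the $r$th word of the first list be followed by the $r$th word of the second. This joins the words into closed paths. Write each as $\gamma^j$ with $\gamma$ primitive, and replace it by $j$ cables $(\gamma,1)$. We obtain a system $c$ that determines the monomial, and $f_c$ is the image of the monomial.

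The future at the $r$th junction is weakly increasing in $r$. Indeed, when two junctions are followed by equal words, the next two junctions come in the same order. The same holds for pasts, so no strands cross at the vertex $0$. By shifting, two strands that cross at $i$ must have distinct prefixes and distinct suffixes. Thus $k_i+1$ pairwise crossing strands at $i$ would give an antidiagonal dividing the monomial. Hence $c$ is admissible, and Proposition~\ref{prop:tri} gives the independence.
\end{proof}

\section{Conclusion}
Matchings with no $(k+1)$-crossing index the tensor invariants of $Sp(2k)$, which suggests a symplectic counterpart of Theorem~\ref{thm:main}. Let $S$ be a compact oriented hyperbolic surface with nonempty geodesic boundary. Define cables and systems using unoriented primitive closed geodesics. Take as strands their lifts to the universal cover, with the usual notion of crossing.

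\begin{conjecture}
The products $f_c$, where $c$ has crossing level at most $k$, form a basis of the coordinate ring of the $Sp(2k,\mathbb C)$ character variety of $S$.
\end{conjecture}

Such a basis would be permuted by the mapping class group. For $k=1$ it is the known basis of simple multicurves~\cite{PS}. Our proof does not cover the conjecture, because the colouring of Section~\ref{sec:basis} relies on each strand having a distinguished past and future.

\end{document}
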